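# Moments and eigenvectors of angular integrals at any coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the probability measure defined by an angular integral over $O(n)$, $U(n)$ or $Sp(2n)$, for the Itzykson–Zuber action and for nonlinear actions with bounded gradient and Hessian. We prove that, however strong the coupling, the integral is weakly coupled inside a narrow window of the spectrum. We deduce that bulk eigenvectors are completely delocalized, satisfy eigenstate thermalization at the optimal rate, and are asymptotically Gaussian. This applies to every polynomial multi-matrix model with bounded matrices, and to every random matrix whose log-density has a Hessian of order $n$. For the Itzykson–Zuber integral over $O(n)$ and $U(n)$ we obtain the large $n$ limit of all bulk Morozov and Shatashvili moments. They obey Wick's rule, with a propagator given in closed form by Matytsin's flow.

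## 1 Introduction

An angular integral is what remains of a matrix integral once the eigenvalues of one matrix have been fixed:

$$Z=\int_{G_{\beta,n}}dO\ e^{\,n\,\mathcal U(OXO^{-1})},\qquad G_{1/2,n}=O(n),\quad G_{1,n}=U(n),\quad G_{2,n}=Sp(2n).\tag{1.1}$$

Here $X$ is real and diagonal, and $dO$ is the Haar measure. We follow Bergère and Eynard [1] in taking $\beta$ to be half of Dyson's index. The normalized integrand is the law of the eigenvectors of $A=OXO^{-1}$. This article describes that law for large $n$, down to individual matrix elements.

#### Linear case

The Itzykson–Zuber integral corresponds to $\mathcal U(A)=\beta\operatorname{Tr}YA$. It is a determinant for $U(n)$ [2], and no comparable formula is known for the other groups. Its leading order was found by Matytsin [3] in terms of a one-dimensional fluid. This was proved by Guionnet and Zeitouni [4] and Guionnet [5]; see also [6].

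#### Moments

Applications also require the averages of products of entries of $O$. For $U(n)$ there are exact formulae due to Morozov [7] and Shatashvili [8], which are still being studied [9]. Bergère and Eynard [1] gave contour integrals for the moments on all three groups, and linear equations for the quadratic ones. The dimension of those integrals grows with $n$. To our knowledge, the large $n$ limit of the individual moments at general coupling was not known, even for $U(n)$.

#### Several matrices

General multi-matrix models lead to nonlinear $\mathcal U$. These integrals have been analysed at small coupling [10], where the local eigenvalue statistics are also known to be universal [11]. For a general potential, Guionnet and Maurel-Segala [12] point out that even the convergence of the free energy is an open problem.

#### Eigenvector universality

Berry's conjecture [13] and the eigenstate thermalization hypothesis of Deutsch and Srednicki [14] predict a universal answer. Eigenvectors should be Gaussian. In the eigenbasis, an observable should be a smooth diagonal plus Gaussian noise of size $n^{-1/2}$. Physicists explain this by an assumed invariance under rotations of nearby eigenvectors [14, 15].

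These predictions are theorems for Wigner matrices [16, 17] and for several generalizations, such as [18]. Those theorems allow discrete entries, and some include the spectral edge. Their proofs start from a local law for the resolvent, obtained from independence of the entries. In (1.1) the entries of $A$ are strongly dependent and the spectrum is frozen. Our proof uses changes of variables in the group instead.

#### Outline of the article

- Section 2 gives the hypotheses and the examples.
- Section 3 proves that narrow windows are weakly coupled. This is the main step.
- Section 4 deduces the optimal bounds.
- Section 5 proves that the fluctuations are Gaussian.
- Section 6 computes the Itzykson–Zuber moments.
- Section 7 is a short conclusion.
- The appendices prove a concentration lemma and the formula for the propagator.

### 1.1 Summary of the main results

Let $u_i$ be the eigenvector of $A$ with eigenvalue $x_i$. The results concern *regular* indices $i$. Every index in the usual bulk is regular. For an arbitrary bounded spectrum, so are all indices but an arbitrarily small fraction. The action need not be small or convex.

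- **Optimal bounds** (Theorem 4.1). For a unit vector $q$, a bounded observable $Q$ and $j\ne i$, we have, with Gaussian tails,

$$\boxed{\ u_i^\dagger q=O(n^{-1/2}),\qquad u_i^\dagger Qu_j=O(n^{-1/2})\ }$$

  and, for $j$ in a macroscopic neighbourhood of $i$,

$$\boxed{\ u_i^\dagger Qu_i-u_j^\dagger Qu_j=O\big(|x_i-x_j|+n^{-1/2}\big).\ }$$

- **Gaussian fluctuations** (Theorem 5.1). The variables $\sqrt n\,u_i^\dagger q$ and $\sqrt n\,u_i^\dagger Qu_j$ behave like independent Gaussians. Their variances are averages of their squares over macroscopic bins of indices. On neighbouring levels, the traceless part of $Q$ is a GOE, GUE or GSE matrix.

- **Itzykson–Zuber moments** (Theorem 6.1). The bulk entries $\sqrt n\,O_{ji}$ converge, with all their moments, to independent Gaussians of variance $w(x_i,y_j)$. The function $w$ is the density of a measure $\Pi$ with respect to the product of the two spectral measures, and

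$$\boxed{\ 1-\iint\frac{\Pi(da,db)}{(x-a)(y-b)}=\exp\left(-\int_0^1dt\int\frac{\rho_t(dc)}{\big((1-t)x+ty-c\big)^2}\right)\ }\tag{1.2}$$

  where $\rho_t$ is Matytsin's flow.

## 2 Definitions and examples

### 2.1 Notations

Let $\mathbb F=\mathbb R,\mathbb C$ or $\mathbb H$, of real dimension $2\beta$. Then $G_{\beta,n}$ is the unitary group of $\mathbb F^n$. We write $\operatorname{Tr}$ for the real part of the trace, $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert–Schmidt norm. With $X=\mathrm{diag}(x_1\le\dots\le x_n)$, set

$$A=OXO^{-1},\qquad u_i=Oe_i,\qquad H(O)=n\,\mathcal U(A),\qquad \mathbb P(dO)=Z^{-1}e^{H(O)}dO .$$

For a matrix $Q$, put $\hat Q=O^{-1}QO$, so that $\hat Q_{ij}=u_i^\dagger Qu_j$. For sets of indices $I,J$, let $\hat Q_{I,J}$ be the corresponding block, and put

$$\hat Q_I=\hat Q_{I,I},\qquad \bar Q_I=\frac{\operatorname{Tr}\hat Q_I}{|I|},\qquad P_I=\sum_{l\in I}u_lu_l^\dagger,\qquad h(I)=\max_{l,m\in I}|x_l-x_m| .$$

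Fix $\kappa\ge1$. A function $Q(A)$, whose values are self-adjoint matrices or vectors, is called **admissible** if

$$\|Q(A)-Q(A')\|_2\le\kappa\|A-A'\|_2,\qquad \mathbb P(\|Q(A)\|>\kappa)\le e^{-n}.$$

**Standing hypothesis.** The function $\mathcal U$ is $C^1$ on an open convex set of self-adjoint matrices containing the orbit of $X$, and its gradient $B(A)=\nabla\mathcal U(A)$ is admissible there.

In particular,

$$\big|\mathcal U(A')-\mathcal U(A)-\operatorname{Tr}B(A)(A'-A)\big|\le\tfrac\kappa2\|A'-A\|_2^2.\tag{2.1}$$

### 2.2 Regular indices

**Definition 2.1.** Let $L\ge1$ and $\delta\ge0$. The index $i$ is $(L,\delta)$-regular if $n/L<i<n-n/L$ and

$$|x_l-x_i|\le L\Big(\frac{|l-i|}n+\delta\Big)\qquad\text{whenever }|l-i|\le n/L .$$

For fixed $\delta>0$ this condition is macroscopic. It holds in the following two situations.

- Suppose the spectral measure of $X$ converges to $\mu$. Define the **bulk** $\Omega_\mu$ as the set of points near which $\mu$ dominates a positive multiple of the Lebesgue measure. The quantile function of $\mu$ is Lipschitz near the corresponding quantiles, and the empirical quantiles converge to it uniformly there. So if $x_i\to x\in\Omega_\mu$, then $i$ is $(L,o(1))$-regular for some $L$.
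- Suppose only that $\|X\|\le R$. Apply the Hardy–Littlewood maximal inequality to the gaps $n(x_{l+1}-x_l)$, whose sum is at most $2Rn$. It shows that all but $O((1+R)n/L)$ indices are $(L,0)$-regular, for $n\ge L$.

Unless stated otherwise, constants $C,c>0$ depend only on $\kappa$ and $L$.

### 2.3 Examples

**• Itzykson–Zuber.** Here $B=\beta Y$, and we only need $Y$ to be bounded.

**• Multi-matrix models.** Let $V$ be any noncommutative polynomial, and consider

$$e^{-n\operatorname{Tr}V(A_1,\dots,A_d)}\prod_a\mathbf 1_{\|A_a\|\le R}\,dA_a .$$

Condition on $A_2,\dots,A_d$ and on the spectrum of $A=A_1$. The gradient $B$ is a polynomial in the matrices, so the hypothesis holds with $\kappa=\kappa(V,R)$. Any self-adjoint polynomial in the matrices is admissible for $\kappa$ large enough, and an eigenvector of $A_2$ counts as a constant vector. The cutoff can be dropped, up to an event of vanishing probability, whenever the norms stay bounded. Sufficient conditions for this are given in [12].

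**• Smooth densities.** Let $A$ have a density proportional to $e^{n\mathcal U(A)}$ on all self-adjoint matrices, and assume only that $B$ is $\kappa$-Lipschitz for $\|\cdot\|_2$. For a unit vector $v$, the translation $A\to A+s\,vv^\dagger$ and (2.1) give

$$\mathbb E\exp\big(ns\,v^\dagger Bv-\kappa ns^2/2\big)\le1 .$$

A union bound over a $1/4$-net of vectors gives $\mathbb P(\|B\|>C)\le e^{-2n}$. After enlarging $\kappa$, the hypothesis therefore holds conditionally on the spectrum, outside a set of spectra of probability $e^{-n}$.

This class contains the Wigner-type matrices whose rescaled entries have log-densities with uniformly bounded second derivatives. It also contains every Gaussian ensemble with covariance at least $1/(\kappa n)$, with any mean and no decay of correlations.

## 3 Reduction to weak coupling

### 3.1 The coupling of a window

For a set $I$ of $k$ indices, let $\Gamma_I$ be the group $SO(k)$, $SU(k)$ or $Sp(2k)$ acting on those coordinates. Write $\mathbb P_I$ and $\mathbb E_I$ for conditioning on the coset $O\Gamma_I$. On a coset, $P_I$ and the columns outside $I$ are constant.

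Let $\operatorname{osc}$ denote the largest minus the smallest eigenvalue. Define the **coupling** of $I$ by

$$\lambda(I)=\frac{n\,h(I)}{|I|}\Big(\operatorname{osc}\hat B_I+h(I)\Big).$$

Let $K$ be in the Lie algebra of $\Gamma_I$, and denote by a prime the quantities at $Oe^K$. We have $\|[K,X]\|_2\le h(I)\|K\|_2$ and $\|[K,\hat B_I]\|_2\le\operatorname{osc}\hat B_I\,\|K\|_2$. Hence

$$\|A'-A\|_2\le h(I)\|K\|_2,\qquad \|\hat B'_I-\hat B_I\|_2\le\big(\operatorname{osc}\hat B_I+\kappa h(I)\big)\|K\|_2 .\tag{3.1}$$

Put $X_s=e^{sK}Xe^{-sK}$. The second derivative of $\operatorname{Tr}\hat BX_s$ in $s$, with $\hat B$ fixed, is $\operatorname{Tr}[\hat B_I,K][K,X_s]$. Together with (2.1), this gives

$$\big|H(Oe^K)-H(O)-n\operatorname{Tr}\hat B[K,X]\big|\le\tfrac\kappa2\,\lambda(I)\,k\,\|K\|_2^2 .\tag{3.2}$$

The Ricci curvature of $\Gamma_I$ is of order $k$, so $\lambda(I)$ compares the action with the curvature. In the bulk, $n\,h(I)/|I|$ is typically of order one at every scale. To make $\lambda(I)$ small we must therefore show that $\hat B_I$ is nearly scalar in operator norm. We first show that $\hat B$ is nearly increasing along the spectrum, and then that it cannot jump.

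### 3.2 Exchange of two vectors

**Lemma 3.1.** Let $0<\eta\le d\le1$ and $a\in\mathbb R$. Let $I,J$ be disjoint sets of at most $\eta n$ indices, with $|x_l-a|\le\eta$ on $I$ and $|x_l-a-d|\le\eta$ on $J$. With probability at least $1-2e^{-\eta n}$,

$$\max\operatorname{spec}\hat B_I\le\min\operatorname{spec}\hat B_J+C\big(d+\sqrt{\eta/d}\big).$$

**Proof.** Take deterministic unit vectors $v,w$ supported on $I,J$ respectively. The reflection $R=1-(v-w)(v-w)^\dagger$ exchanges them. Then

$$RXR-X=d\,(vv^\dagger-ww^\dagger)+D,$$

where $D$ has rank at most $2$ and norm at most $2\eta$. On the event $\|B\|\le\kappa$, (2.1) gives

$$H(OR)-H(O)\ge nd\,\big(v^\dagger\hat Bv-w^\dagger\hat Bw\big)-Cn(\eta+d^2).$$

By Haar invariance, $\mathbb E\,e^{H(OR)-H(O)}=1$. The left side thus exceeds $t$ with probability at most $e^{-t}$.

Let $v,w$ run over nets of mesh $s=\sqrt{\eta/d}$. There are at most $(3/s)^{8\eta n}$ pairs. Choose $t=\eta n(1+8\log(3/s))$. Outside an event of probability $e^{-\eta n}+e^{-n}$, all unit vectors $v,w$ satisfy

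$$v^\dagger\hat Bv-w^\dagger\hat Bw\le C\big(s+s^2\log(3/s)+d\big)\le C(s+d).\qquad\square$$

### 3.3 A jump forces off-diagonal entries

**Lemma 3.2.** Let $0<d\le\gamma\le\varepsilon\le1$. Let $J$ be a set of $k$ indices not containing $i$, with $|x_l-x_i|\le d$ on $J$. The event

$$\mathcal E=\Big\{\|B\|\le\kappa,\quad \hat B_J\ge\hat B_{ii}+\varepsilon,\quad \sum_{l\in J}|\hat B_{li}|^2\le\gamma^2\Big\}$$

has probability at most $e^{Cnd}(C\gamma/\varepsilon)^k$.

**Proof.** We may assume that $\gamma/\varepsilon$ is small. Let $v$ be a uniform unit vector supported on $J\cup\{i\}$, with its phase fixed by $v_i\ge0$. Let $R_v$ be the reflection exchanging $e_i$ and $v$. The matrix $R_vXR_v-X$ has rank at most $2$ and norm at most $2d$.

If $OR_v\in\mathcal E$, then (2.1), applied at $OR_v$, gives $H(OR_v)\le H(O)+Cnd$. Change variables $O\to OR_v$ and average over $v$. This gives

$$\mathbb P(\mathcal E)\le e^{Cnd}\,\sup_O\ \mathrm{Prob}_v(OR_v\in\mathcal E).$$

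Fix $O$, and let $B_0$ be the block $\hat B_{J\cup\{i\}}$ at $O$. Replacing $O$ by $OR_v$ changes $B$ by at most $3\kappa d$ in norm. So if $OR_v\in\mathcal E$, there is a real number $b$ with

$$\|(B_0-b)v\|\le4\kappa\gamma,\qquad B_0\ge b+\varepsilon/2\ \text{ as a quadratic form on }v^\perp .$$

By the min-max principle, the second lowest eigenvalue of $B_0$ is at least $b+\varepsilon/2$. Hence the component of $v$ orthogonal to the lowest eigenvector of $B_0$ has norm at most $8\kappa\gamma/\varepsilon$.

That eigenvector does not depend on $v$. The squared norm of the component therefore has the law $\mathrm{Beta}(\beta k,\beta)$, and the probability is at most $(C\gamma/\varepsilon)^{2\beta k}$. Finally $2\beta\ge1$. $\square$

### 3.4 Weakly coupled windows

**Theorem 3.1.** For every $\lambda_0>0$ there are $\delta_0,c,C>0$, depending on $\lambda_0,\kappa,L$, with the following property. If $i$ is $(L,\delta_0)$-regular, there is a deterministic set $W$ containing $I_0=\{l:|l-i|\le\delta_0n\}$, with $h(W)\le1$, such that

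$$\boxed{\ \mathbb P\big(\lambda(W)\le\lambda_0\big)\ge1-Ce^{-cn}.\ }$$

**Proof.** We may assume that $n$ is large and work on the event $\|B\|\le\kappa$. We choose three small numbers $\varepsilon\ge\theta\ge\gamma$, in this order. Put

$$m=\lceil\kappa^2/\gamma^2\rceil,\qquad r_j=3^{-j}\gamma/L\quad(1\le j\le m),\qquad\delta_0=\theta r_m .$$

By regularity, $|x_l-x_i|\le2L\delta_0$ on $I_0$, and $|x_l-x_i|\le3Lr_j\le\gamma$ when $|l-i|\le2r_jn$.

*First case: the spectrum is very dense on one side.* Suppose that $|x_l-x_i|\le\varepsilon r_j$ for some $j$ and one of the two indices $l=i\pm\lceil r_jn\rceil$. Let $W$ be the smallest interval containing $l$ and $I_0$. Then $|W|\ge r_jn$ and $h(W)\le5L\varepsilon r_j$, so $\lambda(W)\le C\varepsilon$.

*Second case: all these distances exceed $\varepsilon r_j$.* We take $W=I_0$. By the pigeonhole principle, the range $r_jn\le l-i\le2r_jn$ contains a run $J_j$ of $\lfloor\theta r_jn\rfloor$ consecutive indices with $h(J_j)\le6L\theta r_j$. The runs are disjoint. The eigenvalues in $J_j$ lie at a distance between $\varepsilon r_j$ and $3Lr_j$ from $x_i$.

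Apply Lemma 3.1 to $I_0$ and $J_j$, with $\eta=6L\theta r_j$. Its error term is $C(\gamma+\sqrt{\theta/\varepsilon})$. For $\theta$ small enough we obtain, outside an event of exponentially small probability,

$$\max\operatorname{spec}\hat B_W\le\min\operatorname{spec}\hat B_{J_j}+\varepsilon\qquad\text{for every }j.\tag{3.3}$$

Next apply Lemma 3.2 to $i$ and $J_j$, with $d=3Lr_j$. The event $\mathcal E_j$ of that lemma has probability at most

$$\exp\Big(r_jn\big[C+\tfrac\theta2\log(C\gamma/\varepsilon)\big]\Big).$$

This is at most $e^{-r_jn}$ if $\gamma$ is small in terms of $\varepsilon$ and $\theta$. So we may suppose that no $\mathcal E_j$ occurs.

Since $\sum_l|\hat B_{li}|^2\le\kappa^2\le m\gamma^2$, one of the runs satisfies $\sum_{l\in J_j}|\hat B_{li}|^2\le\gamma^2$. As $\mathcal E_j$ does not occur, this run has $\min\operatorname{spec}\hat B_{J_j}<\hat B_{ii}+\varepsilon$. Now (3.3) gives $\hat B_W\le\hat B_{ii}+2\varepsilon$.

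The symmetry $A\to-A$ reverses the spectrum and changes $B$ into $-B$. It gives $\hat B_W\ge\hat B_{ii}-2\varepsilon$. Since $h(W)\le4L\delta_0$ and $|W|\ge\delta_0n$, we again have $\lambda(W)\le C\varepsilon$.

In both cases $C$ depends only on $\kappa$ and $L$, and it suffices to take $\varepsilon$ small. $\square$

## 4 Bounds on the moments

### 4.1 Concentration in a window

**Lemma 4.1.** There is $\lambda_0=\lambda_0(\kappa)>0$ with the following property. Let $|I|=k\ge4$, and fix a coset of $\Gamma_I$. Let $\mathcal G$ be a subset of it with $\mathbb P_I(\mathcal G)\ge1/2$, on which $\lambda(I)\le\lambda_0$. Suppose that a real function $F$ satisfies

$$|F(Oe^K)-F(O)|\le b\|K\|_2\qquad\text{for }O\in\mathcal G,\ K\in\operatorname{Lie}\Gamma_I .\tag{4.1}$$

Then $\mathbb P_I\big(|F-\mathbb E_IF|>bt/\sqrt k\big)\le Ce^{-ct^2}$ for all $t\ge0$.

The proof is in Appendix A. From now on $\lambda_0$ has this value, and $\delta_0$ is given by Theorem 3.1.

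Given an event $\mathcal G$, we call a coset **good** if $\mathbb P_I(\mathcal G)\ge1/2$. By Markov's inequality, the other cosets have total probability at most $2\,\mathbb P(\mathcal G^c)$.

### 4.2 Linear equations

The group $\Gamma_I$ contains the simultaneous change of sign of any two columns in $I$, and this leaves $A$ unchanged. So if $|I|\ge3$, and $q,Q$ depend only on $A$ and on the coset, then

$$\mathbb E_I\,u_l^\dagger q=0,\qquad\mathbb E_I\,\hat Q_{lm}=0\qquad(l\in I,\ m\ne l).\tag{4.2}$$

Let $\omega$ run over the $2\beta$ standard units of $\mathbb F$, and write $z^\omega=\operatorname{Re}(\bar\omega z)$. For distinct $l,m\in I$, let $\partial^\omega_{lm}$ be the derivative along $Oe^{sK}$, where $K=e_l\omega e_m^\dagger-e_m\bar\omega e_l^\dagger$. If $Q$ is self-adjoint and constant on the coset, then

$$\partial^\omega_{lm}H=2n(x_m-x_l)\hat B^\omega_{lm},\qquad\partial^\omega_{lm}\hat Q^\omega_{lm}=\hat Q_{ll}-\hat Q_{mm}.\tag{4.3}$$

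Integrating by parts and summing over $\omega$ gives

$$\beta\,\mathbb E_I\big(\hat Q_{ll}-\hat Q_{mm}\big)=n(x_l-x_m)\,\mathbb E_I\operatorname{Re}\big(\hat Q_{lm}\hat B_{ml}\big).\tag{4.4}$$

For an admissible $Q(A)$, the same identity holds up to $O(|x_l-x_m|)$, because $\|\partial^\omega_{lm}A\|_2=\sqrt2\,|x_l-x_m|$.

**Remark.** In the Itzykson–Zuber case, take $Q=e_je_j^\dagger$, divide (4.4) by $x_l-x_m$, and sum over $m$. The result is the Dunkl-type equation of [1].

### 4.3 Delocalization and thermalization

**Theorem 4.1.** Let $i$ be $(L,\delta_0)$-regular, and let $I_0=\{l:|l-i|\le\delta_0n\}$. Let $q$ and $Q$ be admissible. Let $l\in I_0$ and $I\subset I_0$, let $J$ be any set of indices, and suppose $|I|,|J|\le k$. For $t\ge0$, each of the bounds

$$\boxed{\ |u_l^\dagger q|\le\frac t{\sqrt n},\qquad\big\|(\hat Q-\bar Q_I)_{I,J}\big\|\le C\,h(I)+\frac{C\sqrt k+t}{\sqrt n}\ }$$

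holds with probability at least $1-Ce^{-ct^2}-Ce^{-cn}$.

The choices $I=\{i\}$, $J=\{j\}$ and $I=J=\{i,j\}$ give the bounds announced in Section 1.1. With $t=C\sqrt{\log n}$ they hold for all such pairs simultaneously. The Haar measure shows that the orders $n^{-1/2}$ and $\sqrt{\log n/n}$ cannot be improved.

**Proof.** Take $W$ from Theorem 3.1. Let $\mathcal G$ be the event that $\lambda(W)\le\lambda_0$ and that $B,Q,q$ have norm at most $\kappa$. At a cost $Ce^{-cn}$ in probability, we work on a good coset of $\Gamma_W$.

By (3.1), the real coordinates of $u_l^\dagger q$, $v^\dagger\hat Qw$ and $v^\dagger\hat Bw$ satisfy (4.1) with $b=C$, for any unit vectors $v,w$. Since $|W|\ge\delta_0n$, Lemma 4.1 gives them Gaussian tails on the scale $n^{-1/2}$ around their conditional means. With (4.2), this proves the first bound.

It also shows that $\hat Q_{lm}$ and $\hat B_{lm}$ are $O(n^{-1/2})$ in $L^2(\mathbb P_W)$ for distinct $l,m\in W$. Equation (4.4) and the Cauchy–Schwarz inequality then give

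$$\big|\mathbb E_W(\hat Q_{ll}-\hat Q_{mm})\big|\le C|x_l-x_m| .$$

Using (4.2) again, the conditional mean of $(\hat Q-\bar Q_I)_{I,J}$ has norm at most $Ch(I)$. For its fluctuation, take a union bound over $1/4$-nets of vectors $v,w$ supported on $I,J$. There are at most $9^{8k}$ pairs, which accounts for the term $C\sqrt k$. $\square$

**Remark.** Some condition on the index is necessary. In the Itzykson–Zuber case with $X=e_ne_n^\dagger$ and $Y=2X$, the variable $s=|O_{nn}|^2$ has density proportional to $s^{\beta-1}(1-s)^{\beta(n-1)-1}e^{2\beta ns}$. It converges to $1/2$, so the top eigenvector is localized.

## 5 Gaussian fluctuations

A standard Gaussian $g\in\mathbb F$ has $\mathbb E|g|^2=1$ and $\mathbb E\,e^{\mathrm i\operatorname{Re}(gt)}=e^{-|t|^2/4\beta}$.

### 5.1 One column

We use Stein's method on the group, as Meckes [19] did for the Haar measure. The extra term coming from the action is controlled by the coupling.

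**Lemma 5.1.** In the setting of Lemma 4.1, suppose that $\lambda(I)\le\lambda\le\lambda_0$ on $\mathcal G$. Let $i\in I$, let the vector $\xi$ be constant on the coset, and put $\sigma^2=\frac n{k-1}\|P_I\xi\|^2$. Then

$$\Big|\mathbb E_I\,e^{\mathrm i\sqrt n\operatorname{Re}u_i^\dagger\xi}-e^{-\sigma^2/4\beta}\Big|\le C(\lambda+1/k).$$

**Proof.** Put $z=(u_l^\dagger\xi)_{l\in I}$ and $\phi=\operatorname{Re}z_i$. The norm $\|z\|=\|P_I\xi\|$ is constant on the coset. For $l\ne i$ we have $\partial^\omega_{li}\phi=z_l^\omega$ and $\partial^\omega_{li}z_l^\omega=-\phi$.

For a smooth function $g$, the Haar integral of $\sum_{l,\omega}\partial^\omega_{li}\big(z_l^\omega g(\phi)e^H\big)$ over the coset vanishes. By (4.3), this reads

$$\mathbb E_I\Big[\big(\|z\|^2-|z_i|^2\big)g'(\phi)+\big(R-2\beta(k-1)\phi\big)g(\phi)\Big]=0,\tag{5.1}$$

where

$$R=2n\operatorname{Re}\sum_{l\in I}\hat B_{il}(x_i-x_l)z_l .$$

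Taking $g=1$ and using (4.2) gives $\mathbb E_IR=0$.

The value of $R$ does not change if a real scalar is subtracted from $\hat B_I$. So, by (3.1), $R$ satisfies (4.1) with $b=C\lambda k\|z\|$. Lemma 4.1 gives

$$\mathbb E_I|R|\le C\lambda\sqrt k\,\|z\|,\qquad\mathbb E_I|z_i|^2\le C\|z\|^2/k .$$

Now take $g(\phi)=e^{\mathrm is\sqrt n\phi}$ with $0\le s\le1$, and put $\psi(s)=\mathbb E_I\,g(\phi)$. Equation (5.1) becomes

$$\psi'(s)=-\frac{s\sigma^2}{2\beta}\psi(s)+O\big(\lambda\sigma+\sigma^2/k\big),\qquad\psi(0)=1 .$$

The lemma follows by solving this equation, since $\int_0^1e^{-(1-s^2)\sigma^2/4\beta}ds\le C\min(1,\sigma^{-2})$. $\square$

### 5.2 Several columns

Divide the indices into consecutive bins of $k$ elements. The last bin may be shorter and will not be used. For a constant vector $q$, a constant self-adjoint matrix $Q$, and bins $I,J$, define

$$v(q,I)=\frac nk\|P_Iq\|^2,\qquad f(I,J)=\frac n{k^2}\big\|P_I(Q-\bar Q_I)P_J\big\|_2^2 .$$

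These quantities depend only on the spectral projectors of the bins. They are macroscopic when $k$ is proportional to $n$.

**Theorem 5.1.** Let $k\le\delta_0n$. Let $i_1,\dots,i_p$ be distinct $(L,k/n)$-regular indices, and let $I_a$ be the bin of $i_a$. Let $Q$, the vectors $q_a$ and the scalars $t_{ab}\in\mathbb F$ be constant, with norms at most $\kappa$. Put

$$F=\sqrt n\operatorname{Re}\Big(\sum_au_{i_a}^\dagger q_a+\sum_{b<a}\hat Q_{i_ai_b}t_{ab}\Big),\qquad\Sigma=\sum_av(q_a,I_a)+\sum_{b<a}|t_{ab}|^2f(I_a,I_b).$$

Then, with $C$ depending also on $p$,

$$\boxed{\ \Big|\mathbb E\,e^{\mathrm iF}-\mathbb E\,e^{-\Sigma/4\beta}\Big|\le C\Big(\sqrt{\frac kn}+\frac1{\sqrt k}\Big).\ }$$

The second expectation is the characteristic function of a family which, given $v$ and $f$, consists of independent Gaussians with these variances. One may take $k=\lceil\delta n\rceil$, let $n\to\infty$, and then let $\delta\to0$.

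**Proof.** Put $\varepsilon=\sqrt{k/n}+1/\sqrt k$, which we may assume to be small. Regularity gives $h(I_a)\le Ck/n$. Let $\mathcal G$ be the event that, for all $a,b$,

$$\operatorname{osc}\hat B_{I_a}\le C\sqrt{k/n},\qquad\big\|P_{I_a}(Q-\bar Q_{I_a})P_{I_b}\big\|\le C\sqrt{k/n}.\tag{5.2}$$

By Theorem 4.1, $\mathbb P(\mathcal G^c)\le Ce^{-ck}$, so we may restrict each conditioning below to good cosets. On $\mathcal G$, both $I_a$ and $I_a'=I_a\setminus\{i_b:b<a\}$ have coupling at most $C\sqrt{k/n}$.

*Reduction to one column.* Write $F=\sum_aF_a$ and $\Sigma=\sum_a\Sigma_a$, where

$$F_a=\sqrt n\operatorname{Re}u_{i_a}^\dagger\xi_a,\qquad\xi_a=q_a+\sum_{b<a}(Q-\bar Q_{I_a})u_{i_b}t_{ab},$$

$$\Sigma_a=v(q_a,I_a)+\sum_{b<a}|t_{ab}|^2f(I_a,I_b).$$

Two bins are equal or disjoint. Hence $\xi_a$, the $F_b$ with $b<a$, and all the $\Sigma_b$ are constant on the cosets of $\Gamma_{I'_a}$. We can thus replace $e^{\mathrm iF_a}$ by $e^{-\Sigma_a/4\beta}$ successively for $a=p,\dots,1$, once we know that

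$$\mathbb E\,\big|\mathbb E_{I'_a}e^{\mathrm iF_a}-e^{-\Sigma_a/4\beta}\big|\le C\varepsilon .$$

By Lemma 5.1, and since $|I'_a|=k+O(1)$, it is enough to prove

$$\mathbb E\min\Big(1,\Big|\frac nk\|P_{I'_a}\xi_a\|^2-\Sigma_a\Big|\Big)\le C\varepsilon.\tag{5.3}$$

*The omitted indices.* Suppose $i_b\in I_a$. Averaging the bound of Theorem 4.1 on $\hat Q_{i_bi_b}-\hat Q_{ll}$ over $l\in I_a$ shows that $\hat Q_{i_bi_b}-\bar Q_{I_a}$ is $O(k/n+n^{-1/2})$ in $L^2$. The other terms of $u_{i_b}^\dagger\xi_a$ are $O(n^{-1/2})$ in $L^2$. So replacing $I'_a$ by $I_a$ in (5.3) costs $O(k/n+1/k)$.

*The cross terms.* Put $D=Q-\bar Q_{I_a}$ and expand $\frac nk\|P_{I_a}\xi_a\|^2$. We obtain $v(q_a,I_a)$ and, up to the scalars $t_{ab}$, terms of the forms $u_{i_b}^\dagger\zeta_b$ and $u_{i_b}^\dagger S_{bb'}u_{i_{b'}}$, where

$$\zeta_b=\frac nkP_{I_b}DP_{I_a}q_a,\qquad S_{bb'}=\frac nkP_{I_b}DP_{I_a}DP_{I_{b'}} .$$

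Both are constant on the cosets of $\Gamma_{I_b}$. On a good coset, (5.2) gives $\|S_{bb'}\|\le C$ and $\|\zeta_b\|^2\le Cv(q_a,I_a)$. Moreover $\mathbb E\,v(q_a,I_a)\le C$ by Theorem 4.1. By (4.2) and Lemma 4.1, the terms with $\zeta_b$ and those with $b\ne b'$ contribute $O(k^{-1/2})$.

*The square terms.* Let $S=S_{bb}$. By Lemma 4.1, $\hat S_{i_bi_b}$ differs from its conditional mean by $O(k^{-1/2})$ in $L^2(\mathbb P_{I_b})$. For distinct $l,m\in I_b$, the same lemma gives $\hat S_{lm}=O(k^{-1/2})$ in that norm. It also gives $\hat B_{lm}=O(n^{-1/2})$, because (3.1) and (5.2) allow the constant $C\sqrt{k/n}$ in (4.1). Therefore (4.4) yields

$$\big|\mathbb E_{I_b}(\hat S_{ll}-\hat S_{mm})\big|\le Cn\cdot\frac kn\cdot\frac1{\sqrt{kn}}=C\sqrt{k/n}.$$

Take $l=i_b$ and average over $m$. This shows that $\hat S_{i_bi_b}$ is within $O(\varepsilon)$ of $\frac1k\operatorname{Tr}S=f(I_a,I_b)$ in conditional mean, which proves (5.3). $\square$

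### 5.3 Diagonal elements

**Corollary 5.1.** In Theorem 5.1, suppose that $S=\{i_1,\dots,i_p\}$ lies in one bin $I$ and that $\sqrt n\,h(S)\to0$. Then each rotation of the columns in $S$ changes $\mathbb P$ by $o(1)$ in total variation. For a fixed traceless self-adjoint $p\times p$ matrix $T$, with $C$ depending also on $T$,

$$\Big|\mathbb E\,e^{\mathrm i\sqrt n\operatorname{Tr}T\hat Q_S}-\mathbb E\,e^{-f(I,I)\operatorname{Tr}T^2/2\beta}\Big|\le C\Big(\sqrt{\frac kn}+\frac1{\sqrt k}\Big)+o(1).$$

**Proof.** Let $g$ be a rotation of these columns. By (2.1),

$$|H(Og)-H(O)|\le Cn\,h(S)\big(\operatorname{osc}\hat B_S+h(S)\big).$$

This tends to $0$ in probability by Theorem 4.1. The density $e^{H(Og)-H(O)}$ has mean $1$, so it tends to $1$ in $L^1$. This proves the first claim.

A traceless self-adjoint matrix is conjugate to one with zero diagonal. By the first claim we may assume that $T$ has this form. Now apply Theorem 5.1 with $q_a=0$ and $t_{ab}=2T_{ba}$. $\square$

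## 6 The Itzykson–Zuber moments

Take $\mathcal U(A)=\beta\operatorname{Tr}YA$ with $Y=\mathrm{diag}(y_1\le\dots\le y_n)$. Suppose that $X$ and $Y$ are uniformly bounded, and that their spectral measures converge to measures $\mu,\nu$ of finite logarithmic energy. Any coupling constant can be absorbed into $Y$.

### 6.1 The propagator

Let $G$ be an independent self-adjoint matrix with density proportional to $e^{-\beta n\operatorname{Tr}G^2/2}$, and put

$$\Lambda_t=(1-t)A+tY+\sqrt{t(1-t)}\,G .$$

We use one known result.

**(M)** For each $t\in[0,1]$, the spectral measure of $\Lambda_t$ converges in probability to a deterministic measure $\rho_t$.

For $O(n)$ and $U(n)$, this follows from the large deviation principle of [4] and the uniqueness of the minimizer proved in [5, Theorem 2.1]; see also [6]. The path $\rho_t$ is Matytsin's flow. It minimizes $\iint(u^2\rho+\frac{\pi^2}3\rho^3)\,dx\,dt$ subject to $\partial_t\rho+\partial_x(u\rho)=0$, $\rho_0=\mu$ and $\rho_1=\nu$. For $Sp(2n)$ we take (M) as a hypothesis in this section.

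**Proposition 6.1.** The measure $\Pi_n=\frac1n\sum_{i,j}|O_{ji}|^2\delta_{(x_i,y_j)}$ converges in probability to a deterministic measure $\Pi$. It is characterized by (1.2) for large real $x,y$.

The proof is in Appendix B. For the formal two-matrix model, Eynard [20] expressed the left side of (1.2) through the spectral curve.

### 6.2 Wick's rule

**Theorem 6.1.** On $\Omega_\mu\times\Omega_\nu$, the measure $\Pi$ has a continuous positive density $w$ with respect to $\mu\otimes\nu$. Let $(i_a,j_a)$, $1\le a\le p$, be distinct pairs of indices with $(x_{i_a},y_{j_a})\to(x^a,y^a)\in\Omega_\mu\times\Omega_\nu$. Then

$$\boxed{\ \big(\sqrt n\,O_{j_ai_a}\big)_{a\le p}\ \longrightarrow\ \Big(\sqrt{w(x^a,y^a)}\ g_a\Big)_{a\le p}\ }$$

in law and with all moments, where the $g_a$ are independent standard Gaussians in $\mathbb F$.

In particular Morozov's moment satisfies $n\,\mathbb E|O_{ji}|^2\to w(x,y)$, and every bulk Shatashvili moment converges, after rescaling, to the corresponding sum over pairings.

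**Proof.** Apply Theorem 5.1 with $Q=0$ and $k=\lceil\delta n\rceil$. To each column $i$ that occurs, attach the vector $q=\sum_{a:\,i_a=i}e_{j_a}t_a$, with $t_a\in\mathbb F$ fixed. The variance $v(q,I)$ is then a quadratic form in the $t_a$, with coefficients $\frac nk(P_I)_{j_aj_b}$.

The map $O\to O^{-1}$ exchanges the roles of $X$ and $Y$. Under it, $P_I=O\,\mathbf 1_I\,O^{-1}$ becomes the matrix of the constant projector $\mathbf 1_I$ in the eigenbasis. Theorem 4.1 therefore applies to the entries of $P_I$. Those with $j_a\ne j_b$ tend to zero. The entry $(P_I)_{j_aj_a}$ is within $C\delta^2+o(1)$, in $L^1$, of the average of $(P_I)_{jj}$ over $|j-j_a|\le\delta^2n$.

The measures $\mu,\nu$ have no atoms, so $i_a/n$ and $j_a/n$ converge. Choose $\delta$ so that no limit of $i_a/n$ is a multiple of $\delta$. By Proposition 6.1, the last average, multiplied by $n/k$, converges in probability to a constant $w_\delta(x^a,y^a)$. These constants are bounded uniformly in $\delta$ by Theorem 4.1. We obtain

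$$\limsup_{n\to\infty}\Big|\mathbb E\,e^{\mathrm i\sqrt n\operatorname{Re}\sum_a\overline{O_{j_ai_a}}\,t_a}-e^{-\sum_a|t_a|^2w_\delta(x^a,y^a)/4\beta}\Big|\le C\sqrt\delta .$$

The first term does not depend on $\delta$. The case $p=1$ thus shows that $w_\delta$ has a limit $w$ as $\delta\to0$, and the general case gives the convergence in law. The tails in Theorem 4.1, together with $|O_{ji}|\le1$, give the convergence of all moments.

We now know that $n\,\mathbb E|O_{ji}|^2\to w(x,y)$ along every sequence with $(x_i,y_j)\to(x,y)$ in the bulk. This forces $w$ to be continuous and the convergence to be locally uniform. Summing over $i,j$ identifies $w$ as the density of $\Pi$.

For positivity, use (5.1) with $I=\{1,\dots,n\}$, $\xi=e_j$ and $g(\phi)=\phi$. That identity requires no bound on the coupling, and it gives

$$1-\mathbb E|O_{ji}|^2=2\beta(n-1)\,\mathbb E\phi^2-\mathbb E(R\phi),\qquad R=2n\operatorname{Re}u_i^\dagger B(x_i-A)e_j .$$

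The vector $B(x_i-A)e_j$ is bounded and admissible, so $\mathbb ER^2\le Cn$ by Theorem 4.1. Hence $1\le C(w+\sqrt w)$, and $w>0$. $\square$

## 7 Conclusion

At any fixed coupling, an angular integral becomes weakly coupled in a narrow window around a regular index. This gives optimal delocalization, eigenstate thermalization and Gaussian eigenvectors for multi-matrix models whose large $n$ limit is not even known to exist. In the Itzykson–Zuber case it gives the limit of all bulk moments, with the same propagator for $O(n)$ and $U(n)$.

We have not obtained the compact formula at finite $n$ sought in [1], and the method needs a group, so it is restricted to $\beta=1/2,1,2$. For a general action, the variances are expressed through macroscopic observables, which we do not compute and which may remain random. The spectral edges are not treated. The example in Section 4.3 shows that they require a further hypothesis.

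## Appendix A: Proof of Lemma 4.1

We use the Riemannian Prékopa–Leindler inequality of [21] in the following form. On a compact connected manifold with Ricci curvature at least $r$, suppose that nonnegative functions satisfy

$$f_{1/2}(z)\ge e^{-r\,d(x,y)^2/8}\sqrt{f_0(x)f_1(y)}$$

for all $x,y$ and every midpoint $z$ of $x,y$. Then $\int f_{1/2}\ge(\int f_0\int f_1)^{1/2}$. Deriving concentration from such an inequality is an argument of Maurey [22].

For the Hilbert–Schmidt metric, $\Gamma_I$ has Ricci curvature at least $(k-2)/4\ge k/8$ [23, Appendix F]. Let $\varrho$ be the density of $\mathbb P_I$ with respect to the Haar measure. Let $O\in\mathcal G$, and join it to any point $Oe^K$ by a minimizing geodesic. Apply (3.2) at $O$, once to $K$ and once to $K/2$. The linear terms cancel, and

$$\varrho(Oe^{K/2})\ge e^{-\kappa\lambda_0k\|K\|_2^2}\sqrt{\varrho(O)\varrho(Oe^K)} .$$

Only the first endpoint has to lie in $\mathcal G$.

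Take $\lambda_0=1/(128\kappa)$. For $S\subset\mathcal G$ and any measurable $T$, apply the inequality to

$$f_0=\varrho\mathbf 1_S,\qquad f_1=\varrho\mathbf 1_T,\qquad f_{1/2}=\varrho\,e^{-k\,d(S,T)^2/128}.$$

It gives $\mathbb P_I(S)\,\mathbb P_I(T)\le e^{-k\,d(S,T)^2/64}$.

Let $m$ be a median of $F$ under $\mathbb P_I(\,\cdot\mid\mathcal G)$. Put $S=\mathcal G\cap\{F\le m\}$ and $T=\{F>m+bt/\sqrt k\}$. Then $\mathbb P_I(S)\ge1/4$, and $d(S,T)\ge t/\sqrt k$ by (4.1). Hence $\mathbb P_I(T)\le4e^{-t^2/64}$. The lower tail is treated in the same way. Integrating the tails gives $|\mathbb E_IF-m|\le Cb/\sqrt k$, and the lemma follows. $\square$

## Appendix B: Loop equations

We prove Proposition 6.1. Pass to a subsequence on which the normalized traces of all words in $A,Y$ converge in law to a possibly random trace $\tau$. By Voiculescu's asymptotic freeness theorem [23, Section 5.4], $G$ converges jointly with them to a standard semicircular element, free from $A,Y$. We keep the same letters for the limits. By (M), the law of $\Lambda_t$ under $\tau$ is $\rho_t$.

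For large real $x,y$, put

$$z_t=(1-t)x+ty,\qquad Q=(x-A)^{-1},\qquad R=(z_t-\Lambda_t)^{-1}.$$

**• Rotation of $A$.** Fix $0<t<1$. In the Gaussian density of $\Lambda_t$ given $A$, the term in $\operatorname{Tr}AY$ cancels the Itzykson–Zuber weight. So, given $\Lambda_t$, the matrix $A$ has the weight $e^{\beta n\operatorname{Tr}(A\Lambda_t)/t}$ on its orbit.

Work in an eigenbasis of $\Lambda_t$, with eigenvalues $c_l$. Restrict to the event, of probability tending to one, that these are bounded by a suitable constant. Put $r_l=1/(z_t-c_l)$ and $\psi_{lm}=r_lr_m(r_l-r_m)$.

Let $\Phi$ be a polynomial in normalized traces of words in $A,Y$. Repeat the integration by parts leading to (4.4), now conjugating $A$ and including the factor $\Phi\psi_{lm}$. We obtain

$$\mathbb E\,\Phi\sum_{l,m}\psi_{lm}\Big(Q_{ll}-Q_{mm}-\frac nt(c_l-c_m)\operatorname{Re}(Q_{lm}A_{ml})\Big)=O(1).$$

The error comes from differentiating $\Phi$. It is $O(1)$ by Cauchy–Schwarz, since the gradient of $\Phi$ has norm $O(n^{-1/2})$ and $\|Q\|_2=O(n^{1/2})$.

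Use $\psi_{lm}(c_l-c_m)=(r_l-r_m)^2$, divide by $n^2$, and pass to the limit. Since $\Phi$ is arbitrary, almost surely

$$\tau(QRAR)=\tau(QAR^2)-t\big[\tau(R)\tau(QR^2)-\tau(R^2)\tau(QR)\big].\tag{B.1}$$

By continuity this holds for all $t,x,y$ at once.

**• Evolution in time.** Put $\phi(t)=\tau(QR)$. We have

$$\frac d{dt}(\Lambda_t-z_t)=\frac{(\Lambda_t-z_t)+(x-A)}t-\frac G{2\sqrt{t(1-t)}} .$$

Semicircular integration by parts gives $\tau(QRGR)=2\sqrt{t(1-t)}\,\tau(R)\tau(QR^2)$. Therefore

$$t\phi'+\phi=\tau\big(QR(x-A)R\big)-t\,\tau(R)\tau(QR^2).$$

Insert (B.1) and use $Q(x-A)=1$. The terms in $\tau(QR^2)$ cancel, leaving

$$(t\phi)'=\tau(R^2)\,(1-t\phi).$$

Integrating from $0$ to $1$ gives

$$1-\tau\big((x-A)^{-1}(y-Y)^{-1}\big)=\exp\Big(-\int_0^1\tau(R^2)\,dt\Big).$$

This is (1.2) for the limit of $\Pi_n$ along the subsequence. The right side is deterministic and determines all the moments of that compactly supported limit. Hence the whole sequence $\Pi_n$ converges in probability. $\square$
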